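# Robust Multiclass Linear Classification by Localized Sparse Discriminant Analysis

Claude

*Autonomous unpublished manuscript*

## Abstract

With Gaussian predictors and arbitrarily corrupted labels, a binary linear classifier can be learned in polynomial time up to a constant factor of the optimal error rate OPT. For $K$ classes, the known methods either take time exponential in $K$ and the inverse accuracy, or lose much more than a constant factor. In this paper we close this gap. Our method has error rate at most $40\,\mathrm{OPT}+\epsilon$, and its running time is a fixed polynomial in the dimension $p$, in $K$ and in $1/\epsilon$. It repeatedly solves a sparse discriminant analysis problem inside adaptively chosen Gaussian windows. Either the solution improves the classifier, or the optimal value certifies that a constant fraction of the labels in a window are wrong. For standard Gaussian predictors and a sparse benchmark classifier, the sample size is logarithmic in $p$. The guarantee extends to all predictor distributions with polynomially bounded density relative to the standard Gaussian.

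**Keywords:** Agnostic learning; Discriminant analysis; Label noise; Multiclass classification; Sparsity.

## 1 Introduction

Consider a predictor $X\in\mathbb R^p$ and a class label $Y\in\{1,\ldots,K\}$. A multiclass linear classifier has the form

$$f(x)=\arg\max_k\{\beta_k^Tx+b_k\},\tag{1}$$

with ties resolved in favor of the smallest index. Write $R(f)=\Pr\{f(X)\ne Y\}$, and let OPT be the infimum of $R(f)$ over all rules (1). We assume nothing about $Y$ given $X$, so the labels that disagree with the best linear rule may be placed by an adversary. The goal is to compute, from independent observations, a classifier $\hat Y$ with

$$R(\hat Y)\le C\cdot\mathrm{OPT}+\epsilon.\tag{2}$$

Under standard hardness assumptions, two restrictions are unavoidable even for $K=2$. First, no constant $C$ is attainable in polynomial time for arbitrary distributions of $X$ (Daniely, 2016). Second, for Gaussian $X$, the value $C=1$ is not attainable in time polynomial in $p$ and $1/\epsilon$ (Diakonikolas, Kane and Ren, 2023). The natural target is therefore (2) with Gaussian predictors and a universal constant $C$.

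In the binary case this target has been reached. After the work of Kalai et al. (2008) and Klivans, Long and Servedio (2009), it was attained by Awasthi, Balcan and Long (2017) for hyperplanes through the origin. Diakonikolas, Kane and Stewart (2018) and Diakonikolas et al. (2022) allowed an intercept, and Awasthi et al. (2016) treated sparse hyperplanes.

The multiclass case has remained open. Diakonikolas et al. (2025) attain (2) with a sample size exponential in a polynomial of $K/\epsilon$. To our knowledge, the best fully polynomial guarantees are those of Diakonikolas, Iakovidis and Ma (2026). They obtain error $\tilde O(K^{3/2}\sqrt{\mathrm{OPT}})+\epsilon$ in general, $O(\mathrm{OPT})+\epsilon$ for $K=3$, and $\mathrm{poly}(K)\,\mathrm{OPT}+\epsilon$ under a geometric regularity condition on the classifier.

We prove that (2) holds with $C=40$, for every $K$, in time polynomial in $p$, $K$ and $1/\epsilon$, with no regularity condition. Our starting point is an idea of Mai, Yang and Zou (2015), developed for the linear discriminant analysis model with clean labels. They estimate all discriminant directions at once by minimizing a convex quadratic function with a group lasso penalty. We use both the minimizer and the minimum value of such a program.

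Section 2 reviews the existing proposals and presents ours. Section 3 states the theoretical results. The proofs are in the appendices.

## 2 Method

### 2.1 Existing proposals

The method of Diakonikolas et al. (2025) builds a subspace that approximately contains the vectors $\beta_k$. It conditions on a fine grid in the subspace found so far, and the size of the grid causes the exponential cost.

A cheaper approach is to learn one binary rule for each pair of classes and combine the rules (Hastie and Tibshirani, 1998; Diakonikolas, Iakovidis and Ma, 2026). This meets two obstacles. The predictors belonging to two given classes are not Gaussian, and may occupy a very thin region. Moreover, one wrong label enters $K-1$ binary problems, so that separate error bounds add up to a multiple of $K\cdot\mathrm{OPT}$. Discarding a suspicious observation from all pairs at once would remove the second obstacle. However, it aggravates the first, because the retained data then have no particular shape.

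For clean Gaussian classes with means $\mu_k$ and common covariance $\Sigma$, Mai, Yang and Zou (2015) estimate the directions $\Sigma^{-1}(\mu_k-\mu_1)$ by minimizing

$$\sum_{k=2}^K\Big\{\tfrac12\theta_k^T\hat\Sigma\theta_k-(\hat\mu_k-\hat\mu_1)^T\theta_k\Big\}+\lambda\sum_{a=1}^p\|\theta_{\cdot a}\|.\tag{3}$$

Here $\theta_{\cdot a}$ collects the coefficients of the $a$th predictor, and $\|\cdot\|$ is the Euclidean norm. A minimum value near zero says that no sparse direction separates the class means. We would like to conclude from this that many labels are wrong. That conclusion is false in general, as Section A.1 shows, but it becomes true after a suitable reweighting.

### 2.2 Our proposal

Let $\gamma=N(0,I_p)$. Suppose that the law of $X$ has density at most $\Lambda$ with respect to $\gamma$; the standard Gaussian case is $\Lambda=1$. We write $E$ for expectation over $(X,Y)$, and $G(T)=\int T\,dG$ for a measure $G$.

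For each pair $\alpha=(i,j)$ with $i<j$, let $\sigma_\alpha(y)=1(y=i)-1(y=j)$. We maintain a score $F_\alpha(x)$ for each pair, and one weight $w(x,y)\in[0,1]$ shared by all pairs. The classifier is

$$\hat Y(x)=k\quad\text{if }\sigma_\alpha(k)F_\alpha(x)>0\text{ for every pair }\alpha\text{ containing }k.\tag{4}$$

At most one class qualifies. If none does, we set $\hat Y(x)=1$.

Let $\phi(z)=\frac12-z$ for $z\le0$ and $\phi(z)=\frac12(1-z)_+^2$ for $z>0$. Define the total loss and the residual weights by

$$\Phi=\sum_\alpha E\big[w\,|\sigma_\alpha|\,\phi(\sigma_\alpha F_\alpha)\big],\qquad r_\alpha=w\,|\sigma_\alpha|\,|\phi'(\sigma_\alpha F_\alpha)|.$$

Then $0\le r_\alpha\le w$. If $\hat Y(x)\ne y$, some pair containing $y$ has $\sigma_\alpha(y)F_\alpha(x)\le0$, and for that pair $r_\alpha=w$. Hence

$$R(\hat Y)\le E(1-w)+\sum_\alpha Er_\alpha.\tag{5}$$

Fix a residual weight $r$. For a nondegenerate Gaussian distribution $G$, define its *window* $g_G$, the mass $Z(G)$ inside the window, and the localized distribution $Q$ by

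$$g_G=\Big(\frac{dG}{d\gamma}\Big)^{1/2},\qquad Z(G)=E[r\,g_G],\qquad Q(T)=\frac{E[r\,g_G\,T]}{Z(G)}.\tag{6}$$

The square root ensures that, for every function $T$ of $x$,

$$E[g_G^2T^2]\le\Lambda\,G(T^2).\tag{7}$$

We choose $G$ to be an approximate local maximizer of $Z$. The first-order condition forces $Q$ to have nearly the same mean and covariance as $G$. The second-order condition bounds the fourth moments of $Q$ by a constant multiple of those of $G$. Both hold however irregular $r$ may be.

Let $\mathcal A$ be the set of pairs whose residual mass is not yet small. For $\alpha\in\mathcal A$, let $G_\alpha=N(m_\alpha,\Sigma_\alpha)$ be the Gaussian chosen for $r_\alpha$, with window $g_\alpha$. Put

$$z_\alpha(x)=\begin{pmatrix}1\\x-m_\alpha\end{pmatrix},\qquad S_\alpha=\begin{pmatrix}1&0\\0&\Sigma_\alpha\end{pmatrix},\qquad\delta_\alpha=E[r_\alpha g_\alpha\sigma_\alpha z_\alpha].$$

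Given estimates $\hat\delta_\alpha$, we minimize the localized version of (3),

$$\hat{\mathcal L}(\theta)=\sum_{\alpha\in\mathcal A}\Big\{\frac\Lambda2\theta_\alpha^TS_\alpha\theta_\alpha-\hat\delta_\alpha^T\theta_\alpha\Big\}+\lambda\sum_{a=0}^p\|\theta_{\cdot a}\|.\tag{8}$$

If the minimum is clearly negative, adding $g_\alpha\theta_\alpha^Tz_\alpha$ to each $F_\alpha$ decreases $\Phi$. Otherwise, every linear classifier disagrees with a constant fraction of the labels in each window, and we reduce $w$ inside one window. Because $w$ is shared, the weight of a wrong label can be removed only once. This is why the approximation factor does not depend on $K$.

### 2.3 Connections with existing binary methods

Several ingredients come from the binary and robust estimation literature.

- Awasthi, Balcan and Long (2017) localize to a band around the current hyperplane. Diakonikolas, Kane and Stewart (2018) use a Gaussian weight in place of the band.
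- Removing weight so that a fixed fraction of it is corrupted is the filtering principle of Klivans, Long and Servedio (2009) and Diakonikolas et al. (2016).
- Bounded residual weights come from hard-core sets and smooth boosting (Impagliazzo, 1995; Servedio, 2003).
- Our semidefinite relaxation follows d'Aspremont et al. (2007) and Balakrishnan et al. (2017).

The new ingredient is the choice of window by maximizing (6). It needs no current hyperplane, and it applies to arbitrarily thinned data. Its purpose resembles that of the preconditioning in Blum et al. (1998) and Forster (2002), but the resulting constants do not depend on the dimension.

### 2.4 Algorithm

The inputs are $\epsilon\in(0,1)$, the bound $\Lambda\ge1$, and a sparsity level $s\in\{1,\ldots,p\}$. The choice $s=p$ imposes no sparsity. Set

$$\tau=\frac{\epsilon}{2K^2},\qquad\kappa=4\Big(\frac\Lambda\tau\Big)^4,\qquad t=\frac1{300s\kappa^2},\qquad\zeta=\frac{\tau t^2}{500},$$

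$$\lambda=K\zeta,\qquad\Gamma=\frac{\tau^2}{5000\Lambda},\qquad B=\frac{90\Lambda}{\tau}.$$

To *estimate* a list of expectations means to compute their median-of-means estimates from a fresh batch of observations. The batch will be large enough to make every error at most $\zeta$.

Call a polynomial $T$ of degree at most two *standardized* if $G(T)=0$ and $G(T^2)=1$. For such $T$, let $G_T^\pm$ be the probability measures proportional to $e^{\pm2tT}G$. The window search rests on the following lemma.

**Lemma 1.** *Let $T$ be standardized and $Z(G)>0$. Then $G_T^\pm$ are nondegenerate Gaussian distributions. If $Z(G_T^\pm)\le(1+t^2/100)Z(G)$ for both signs, then*

$$|Q(T)|\le2t,\qquad Q(T^2)\le2.06.$$

Below, $\langle\cdot,\cdot\rangle$ is the trace inner product and $\|V\|_1$ is the sum of the absolute entries of $V$.

**Algorithm 1** (Window for a residual weight $r$).

1. Initialize $G=\gamma$.
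2. Write $G=N(m,\Sigma)$, $\xi=x-m$ and $\psi=\mathrm{vec}(\xi\xi^T-\Sigma)$. Compute $A_0=G(\psi\psi^T)$ and estimate $A=E[r\,g_G\,\psi\psi^T]$ by $\hat A$. Find a feasible $\hat V$ that maximizes $\langle\hat A,V\rangle$, up to an additive error $\zeta$, subject to
$$V\succeq0,\qquad\langle A_0,V\rangle\le1,\qquad\|V\|_1\le s^2\kappa^2.$$
Factor $\hat V=\sum_{l\le p^2}c_lc_l^T$.
3. List the entries of $\xi$, the entries of $\psi$, and the polynomials $c_l^T\psi$. Drop those that vanish identically and standardize the others. Estimate $Z(G)$ and all $Z(G_T^\pm)$ for $T$ in the list.
4. If some $\hat Z(G_T^\pm)$ exceeds $\hat Z(G)+3\zeta$, replace $G$ by that Gaussian and return to Step 2. Otherwise output $G$.

**Algorithm 2** (Localized sparse discriminant analysis).

1. Initialize $w=1$ and $F_\alpha=0$ for all $\alpha$.
2. Estimate all $Er_\alpha$. Let $\mathcal A$ consist of the pairs whose estimate is at least $2\tau$. If $\mathcal A$ is empty, output (4).
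3. For each $\alpha\in\mathcal A$, obtain $G_\alpha$ from Algorithm 1 and estimate $\delta_\alpha$. Find $\hat\theta$ that minimizes (8) up to an additive error $\Gamma$.
4. Do one of the following, and return to Step 2.
   - (a) If $\hat{\mathcal L}(\hat\theta)\le-\Gamma$, replace $F_\alpha$ by $F_\alpha+g_\alpha\hat\theta_\alpha^Tz_\alpha$ for every $\alpha\in\mathcal A$.
   - (b) Otherwise, take any one $\alpha\in\mathcal A$ and replace $w$ by $w-r_\alpha\min(g_\alpha,B)/B$.

Since $r_\alpha\le w$, the weight stays in $[0,1]$. The functions $w$ and $F_\alpha$ are stored as lists of updates, and are evaluated at a point by replaying the updates.

## 3 Theory

We count arithmetic operations on real numbers, including exponentials and square roots. Throughout, $C$ denotes a universal constant whose value may change. We use one condition on the distribution and one on the benchmark classifier $f:\mathbb R^p\to\{1,\ldots,K\}$.

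**(C1)** The law of $X$ has density at most $\Lambda$ with respect to $\gamma$.

**(C2)** For each pair $\alpha$ there is an affine function $L_\alpha\not\equiv0$, involving at most $s$ predictors, such that $\sigma_\alpha(f(x))L_\alpha(x)\ge0$ for all $x$.

Condition (C1) covers, for example, a standard Gaussian conditioned on an unknown event of probability at least $1/\Lambda$.

Condition (C2) holds for every rule (1) that involves at most $s$ predictors. For $\alpha=(i,j)$, take $L_\alpha$ to be the difference between the $i$th and $j$th scores. If this difference vanishes identically, class $j$ is never predicted and we take $L_\alpha=1$. With $s=p$, the separating hyperplane theorem shows that (C2) also holds for every classifier whose classes are convex sets.

**Theorem 1.** *Assume (C1) and let $\nu\in(0,1)$. Algorithm 2 can be run with*

$$n\le(sK\Lambda/\epsilon)^C\log(2p/\nu)$$

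*observations, in time polynomial in $p$ and this bound, so that the following holds with probability at least $1-\nu$. For every measurable $f$ satisfying (C2),*

$$R(\hat Y)\le40\,R(f)+\epsilon.$$

*The classifier $\hat Y$ can be evaluated within the same time bound.*

Next, we drop sparsity and allow the Gaussian distribution to be unknown. This answers the question posed in Section 1.

**Theorem 2.** *Let $X\sim N(\mu,\Sigma_0)$, where $\mu$ and the nonsingular matrix $\Sigma_0$ are unknown, and let $Y$ be arbitrary. There is an algorithm with sample size and running time polynomial in $p$, $K$, $1/\epsilon$ and $\log(1/\nu)$ whose output satisfies*

$$R(\hat Y)\le40\,\mathrm{OPT}+\epsilon$$

*with probability at least $1-\nu$.*

**Remark.** The output (4) is not itself of the form (1). The constant 40 and the polynomial exponents have not been optimized, and the exponents are large. For $K=2$ and Gaussian predictors, the methods cited in Section 1 are much faster.

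## 4 Summary

We have shown that multiclass linear classifiers can be learned under Gaussian predictors and arbitrary label noise, up to a universal constant factor, in fully polynomial time. Inside a locally optimal Gaussian window, the penalized quadratic program of sparse discriminant analysis either improves the classifier or locates wrong labels. The same argument gives a sample size logarithmic in the dimension for sparse rules. It remains open whether the output can be made linear, and whether the result extends to all log-concave predictors.

## Appendices

### A.1 Connections with Fisher's discriminant analysis

Fix a pair, and suppose that $Q$ has exactly the mean $m$ and covariance $\Sigma$ of $G$. Let $q_+,q_->0$ be the two class probabilities under $Q$. Let $\Delta$ be the difference of the class means and $\Sigma_w$ the within-class covariance. Then

$$Q\{\sigma(X-m)\}=2q_+q_-\Delta,\qquad\Sigma=\Sigma_w+q_+q_-\Delta\Delta^T.$$

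The slope of the unpenalized population minimizer of (8) is therefore proportional to $\Sigma^{-1}\Delta$, and hence to $\Sigma_w^{-1}\Delta$. This is Fisher's direction for the localized data.

To see why localization is needed, cut the first coordinate at $-a$, $0$ and $a$ to form four classes, with $a$ small. The means of the two middle classes differ by about $a$. Now give the label of the right middle class to a suitable set of probability $O(a^2)$ near $X_1=-1$. The two means become equal and Fisher's direction vanishes. Yet only an $O(a)$ fraction of the labels in this pair are wrong. The fourth moment bound in Lemma 3 excludes this behavior inside a window.

### A.2 Technical Proofs

**Proof of Lemma 1.** In suitable affine coordinates, $T=\sum_l\{a_l(y_l^2-1)+b_ly_l\}$, where the $y_l$ are independent standard normal variables under $G$. Standardization gives $\sum_l(2a_l^2+b_l^2)=1$, so $|a_l|\le1/\sqrt2$.

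Let $h=\pm2t$, and note that $t<1/1000$. Then $1-2ha_l>0$, so $G_T^\pm$ are nondegenerate Gaussians. Moreover,

$$\log G(e^{hT})=\sum_l\Big\{-ha_l-\tfrac12\log(1-2ha_l)+\frac{h^2b_l^2}{2(1-2ha_l)}\Big\}\le\frac{h^2}{2(1-\sqrt2|h|)}\le2.006\,t^2.$$

Here we used $-x-\log(1-x)\le x^2/\{2(1-|x|)\}$ for $|x|<1$.

The window of $G_T^\pm$ is $g_Ge^{\pm tT}/G(e^{\pm2tT})^{1/2}$. Therefore

$$Q(e^{\pm tT})=\frac{Z(G_T^\pm)}{Z(G)}\,G(e^{\pm2tT})^{1/2}\le(1+t^2/100)\,e^{1.003t^2}\le1+1.03\,t^2.$$

The inequality $e^x\ge1+x$ gives $|Q(T)|\le1.03t$. Averaging over the two signs and using $\cosh x\ge1+x^2/2$ gives $Q(T^2)\le2.06$. ∎

The proof of Theorem 1 uses four more lemmas. In all of them we assume (C1), and we assume that every estimate has error at most $\zeta$.

**Lemma 2.** *Let $0\le r\le1$ and $G=N(m,\Sigma)$. Then $Z(G)\le\sqrt\Lambda$. If $Z(G)\ge\tau$, all eigenvalues of $\Sigma$ lie in $[1/\kappa,\kappa]$.*

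**Proof.** The first claim follows from (7) and the Cauchy–Schwarz inequality. For the second, let $d_l$ be the eigenvalues of $\Sigma$. A Gaussian integral gives

$$\frac\tau\Lambda\le\frac{Z(G)}\Lambda\le\gamma(g_G)=\exp\Big\{-\tfrac14m^T(I+\Sigma)^{-1}m\Big\}\prod_l\Big(\frac{2\sqrt{d_l}}{1+d_l}\Big)^{1/2}.$$

Every factor on the right is at most one. Hence $2\min(d_l^{1/2},d_l^{-1/2})\ge(\tau/\Lambda)^2$ for each $l$, which is the claim. ∎

**Lemma 3.** *Suppose $0\le r\le1$ and $Er\ge\tau$. Algorithm 1 stops after at most $\sqrt\Lambda/\zeta$ moves, and every iterate satisfies $Z(G)\ge\tau$. Let $G=N(m,\Sigma)$ be the output. If $v$ has at most $s$ nonzero entries and $v^T\Sigma v=1$, then $\|v\|_1\le\sqrt{s\kappa}$, and $u=v^T(X-m)$ satisfies*

$$|Q(u)|\le0.01,\qquad|Q(u^2)-1|\le0.01,\qquad Q(u^4)\le5.22.$$

**Proof.** Initially $Z(\gamma)=Er\ge\tau$, and each move increases $Z$ by at least $\zeta$. Lemma 2 then bounds the number of moves. It also gives $\|v\|^2\le\kappa$, and hence $\|v\|_1\le\sqrt{s\kappa}$.

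At termination, every listed $T$ satisfies

$$Z(G_T^\pm)\le Z(G)+5\zeta\le(1+t^2/100)Z(G).$$

Thus Lemma 1 applies to every listed polynomial.

We have $G(\xi_a^2)\le\kappa$ and $G(\psi_{ab}^2)=\Sigma_{aa}\Sigma_{bb}+\Sigma_{ab}^2\le2\kappa^2$. It follows that $|Q(\xi_a)|\le2t\sqrt\kappa$ and $|Q(\psi_{ab})|\le3t\kappa$. Summing against $v$ yields

$$|Q(u)|\le2t\sqrt s\,\kappa\le0.01,\qquad|Q(u^2)-1|\le3ts\kappa^2=0.01.$$

For the fourth moment, apply Lemma 1 to the polynomials $c_l^T\psi$:

$$\langle A,\hat V\rangle=Z(G)\sum_lQ\{(c_l^T\psi)^2\}\le2.06\,Z(G)\langle A_0,\hat V\rangle\le2.06\,Z(G).$$

Let $c=\mathrm{vec}(vv^T)/\sqrt2$ and $V=cc^T$, so that $c^T\psi=(u^2-1)/\sqrt2$. Then $\langle A_0,V\rangle=1$ and $\|V\|_1=\|v\|_1^4/2\le s^2\kappa^2$, so $V$ is feasible. By the near-optimality of $\hat V$ and the entrywise accuracy of $\hat A$,

$$\tfrac12Z(G)\,Q\{(u^2-1)^2\}=\langle A,V\rangle\le\langle A,\hat V\rangle+(2s^2\kappa^2+1)\zeta\le2.07\,Z(G).$$

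The last step uses $3s^2\kappa^2\zeta\le0.01\tau$. Finally,

$$Q(u^4)=Q\{(u^2-1)^2\}+2Q(u^2)-1\le5.22.\qquad∎$$

Now fix $f$ satisfying (C2), and let $N=\{(x,y):f(x)\ne y\}$ be the set of wrong labels. For $\alpha\in\mathcal A$ we have $Er_\alpha\ge2\tau-\zeta\ge\tau$, so Lemma 3 applies. Write $Z_\alpha$ and $Q_\alpha$ for the quantities (6) associated with $r_\alpha$ and $G_\alpha$.

**Lemma 4.** *If $\alpha\in\mathcal A$ and $Q_\alpha(N)\le1/36$, there is a vector $\eta\in\mathbb R^{p+1}$ with*

$$\eta^TS_\alpha\eta=1,\qquad\|\eta\|_1\le2\sqrt{s\kappa},\qquad\delta_\alpha^T\eta\ge\tau/25.$$

**Proof.** We omit the subscript $\alpha$. Multiply the function $L$ in (C2) by a positive constant so that $G(L^2)=1$. Then $L=\eta^Tz=a_0+a_1u$, where $a_0^2+a_1^2=1$ and $u$ is as in Lemma 3. The first two claims follow.

Let $\|\cdot\|_4$ denote the norm of $L^4(Q)$. By Lemma 3,

$$Q(L^2)\ge0.98,\qquad\|L\|_4^2\le(|a_0|+|a_1|\|u\|_4)^2\le1+\|u\|_4^2\le3.3.$$

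Hölder's inequality gives $Q(L^2)\le Q(|L|)^{2/3}Q(L^4)^{1/3}$. Hence

$$Q(|L|)\ge0.98^{3/2}/3.3>0.29.$$

Under $Q$ we have $|\sigma|=1$ almost surely, and outside $N$ condition (C2) gives $\sigma L=|L|$. A second application of Hölder's inequality yields

$$Q(\sigma L)\ge Q(|L|)-2\|L\|_4\,Q(N)^{3/4}\ge0.29-2\sqrt{3.3}\cdot36^{-3/4}\ge\frac1{25}.$$

Since $\delta^T\eta=Z\,Q(\sigma L)$ and $Z\ge\tau$, the last claim follows. ∎

**Lemma 5.** *Step 4(a) decreases $\Phi$ by at least $\Gamma$. Step 4(b) does not increase $\Phi$, and its new weight $w'$ satisfies*

$$E[(w-w')1_N]\ge\frac1{40}E(w-w'),\qquad E[(w-w')1_N]\ge\frac\tau{40B}.$$

**Proof.** Let

$$\mathcal L(\theta)=\sum_{\alpha\in\mathcal A}\Big\{\frac\Lambda2\theta_\alpha^TS_\alpha\theta_\alpha-\delta_\alpha^T\theta_\alpha\Big\}.$$

There are at most $K^2$ pairs, so $\|\hat\delta_{\cdot a}-\delta_{\cdot a}\|\le K\zeta=\lambda$ for every $a$. Consequently, for all $\theta$,

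$$\mathcal L(\theta)\le\hat{\mathcal L}(\theta)\le\mathcal L(\theta)+2\lambda\sum_a\|\theta_{\cdot a}\|.\tag{9}$$

Consider Step 4(a), and put $h_\alpha=g_\alpha\hat\theta_\alpha^Tz_\alpha$. The derivative $\phi'$ is nonpositive and 1-Lipschitz. The change in $\Phi$ is therefore at most

$$\sum_{\alpha\in\mathcal A}\Big\{-E[r_\alpha\sigma_\alpha h_\alpha]+\tfrac12Eh_\alpha^2\Big\}.$$

We have $E[r_\alpha\sigma_\alpha h_\alpha]=\delta_\alpha^T\hat\theta_\alpha$, and (7) gives $Eh_\alpha^2\le\Lambda\hat\theta_\alpha^TS_\alpha\hat\theta_\alpha$. So the change is at most $\mathcal L(\hat\theta)\le\hat{\mathcal L}(\hat\theta)\le-\Gamma$.

Next, suppose that $Q_\alpha(N)\le1/36$ for some $\alpha\in\mathcal A$. Take $\theta_\alpha=\tau\eta/(25\Lambda)$ with $\eta$ from Lemma 4, and set the other columns of $\theta$ to zero. Then

$$\mathcal L(\theta)\le-\frac{\tau^2}{1250\Lambda}=-4\Gamma,\qquad2\lambda\sum_a\|\theta_{\cdot a}\|\le\frac{4K\zeta\tau\sqrt{s\kappa}}{25\Lambda}\le\Gamma.$$

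The last inequality holds because $\kappa\ge K$ implies $\zeta\le\tau/(800K\sqrt{s\kappa})$. By (9), the minimum of $\hat{\mathcal L}$ is at most $-3\Gamma$. Thus $\hat{\mathcal L}(\hat\theta)\le-2\Gamma$, and Step 4(a) is taken.

It follows that whenever Step 4(b) is taken, the chosen pair has $Q_\alpha(N)>1/36$. The removed weight satisfies $E(w-w')\le Z_\alpha/B$. Using $\min(g,B)\ge g-g^2/(4B)$ and (7), we also obtain

$$B\,E[(w-w')1_N]\ge Z_\alpha Q_\alpha(N)-\frac\Lambda{4B}\ge\frac{Z_\alpha}{36}-\frac\tau{360}\ge\frac{Z_\alpha}{40}.$$

Together with $Z_\alpha\ge\tau$, this proves both inequalities. Finally, decreasing $w$ cannot increase $\Phi$, because $\phi\ge0$. ∎

**Proof of Theorem 1.** Suppose first that every estimate has error at most $\zeta$.

Initially $\Phi=(K-1)/2$, and $\Phi$ is always nonnegative. By Lemma 5, Step 4(a) occurs at most $K/(2\Gamma)$ times. The total weight is at most one, so Step 4(b) occurs at most $40B/\tau$ times. Thus the algorithm terminates.

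At termination $Er_\alpha\le3\tau$ for every pair, so $\sum_\alpha Er_\alpha\le\epsilon$. Summing the first inequality of Lemma 5 over all occurrences of Step 4(b) gives

$$E(1-w)\le40\,E[(1-w)1_N]\le40\,R(f).$$

By (5), $R(\hat Y)\le40R(f)+\epsilon$. Neither the algorithm nor the accuracy event depends on $f$, so this holds for all $f$ satisfying (C2) simultaneously.

We now bound the sample size. By Lemma 3 and the counts above, an accurate run uses at most $M=(sK\Lambda/\epsilon)^C$ batches. Each batch estimates at most $CK^2p^4$ expectations.

Condition on the earlier batches, and suppose that their estimates were accurate. The functions to be averaged in the next batch are then fixed. By (7) and Lemma 2, their second moments are bounded as follows:

- by $1$ for $r_\alpha$;
- by $\Lambda$ for $r\,g_G$, whatever the Gaussian $G$;
- by $\Lambda\kappa$ for the entries of $r_\alpha g_\alpha\sigma_\alpha z_\alpha$;
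- by $C\Lambda\kappa^4$ for the entries of $r\,g_G\,\psi\psi^T$.

For a variable with variance at most $v_0$, the median-of-means estimate from $Cv_0\zeta^{-2}\log(2/\nu')$ observations has error at most $\zeta$ with probability at least $1-\nu'$ (Lugosi and Mendelson, 2019, Theorem 2). Hence batches of size

$$C\Lambda\kappa^4\zeta^{-2}\log(MK^2p^4/\nu)$$

make all estimates accurate with probability at least $1-\nu$, by a union bound. Multiplying by $M$ gives the stated sample size.

It remains to bound the running time. The semidefinite program has polynomial size. Its feasible set is bounded and contains a ball of inverse polynomial radius around a small multiple of the identity. It can therefore be solved to accuracy $\zeta$ in polynomial time by the ellipsoid method.

The quadratic part of (8) has eigenvalues in $[\Lambda/\kappa,\Lambda\kappa]$. Proximal gradient descent with group soft-thresholding therefore reaches accuracy $\Gamma$ in polynomial time. The remaining steps are matrix operations and evaluations of polynomially many stored updates. If an inaccurate run exceeds these budgets, we stop it and return a constant classifier. ∎

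**Proof of Theorem 2.** Compute the sample mean $\hat\mu$ and covariance $\hat\Sigma$ from $Cp^2\{p+\log(2/\nu)\}$ observations. By standard Gaussian concentration (Vershynin, 2018, Theorems 3.1.1 and 4.6.1), with probability at least $1-\nu/2$,

$$\Big(1-\frac1{4p}\Big)\Sigma_0\preceq\hat\Sigma\preceq\Big(1+\frac1{4p}\Big)\Sigma_0,\qquad(\hat\mu-\mu)^T\Sigma_0^{-1}(\hat\mu-\mu)\le\frac1{4p}.$$

For a new observation, put $X'=\{(1+1/p)\hat\Sigma\}^{-1/2}(X-\hat\mu)$. Conditionally on the first sample, $X'\sim N(a,D)$, where

$$\|a\|^2\le\frac1{4p},\qquad e^{-5/(4p)}I\preceq D\preceq\Big(1-\frac1{3p}\Big)I.$$

The supremum of its density with respect to $\gamma$ is

$$(\det D)^{-1/2}\exp\Big\{\tfrac12a^T(I-D)^{-1}a\Big\}\le e^{5/8+3/8}<3.$$

Thus $X'$ satisfies (C1) with $\Lambda=3$. An invertible affine map preserves the family (1), and hence preserves OPT. Apply Theorem 1 to $(X',Y)$ with $s=p$ and failure probability $\nu/2$, and take the infimum over the rules (1). ∎
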